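\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\D{\mathbb D}
\def\so{\mathbb S^1}\def\A{\mathcal A}\def\ve{\varepsilon}\def\va{\varphi}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\tr}{tr}

\title{Integrability of the limit problem\\ in the anisotropic Ginzburg-Landau model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the planar Frank equation with unequal splay and bend constants, which governs the limits of minimizers of the anisotropic Ginzburg-Landau energy, is integrable. Up to M\"obius maps, its solutions correspond to pairs formed by a holomorphic quadratic differential and a solution of the elliptic sine-Gordon equation. The elastic anisotropy is the spectral parameter. We deduce the general local solution, families of elementary solutions, a classification of point defects, and a representation formula for the limits of minimizers with boundary datum of negative degree. No smallness of the anisotropy is assumed.
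\end{abstract}

\section{Introduction}

For the standard Ginzburg-Landau energy in a planar domain, Bethuel, Brezis, and H\'elein \cite{bbh} proved that minimizers converge, and they identified the limit. It has the form $f/|f|$, where $f$ is meromorphic with its zeros or poles at the vortices. Their formula for the renormalized energy, and much of the later theory, rests on this description. In the Frank theory of nematics, however, the divergence and the curl carry different weights. The limit then solves a quasilinear equation, the planar Frank equation, for which no comparable description has been available.

In this anisotropic setting, Colbert-Kelly and Phillips \cite{ckp} proved convergence of minimizers for data of positive degree. For negative degree, Golovaty, Mironescu, and Sternberg \cite{gms} began to extend the analysis of \cite{bbh}, obtaining {\it a priori} estimates and the leading term of the energy. Kowalczyk, Lamy, and Smyrnelis \cite{kls} constructed entire solutions, and Venkatraman \cite{ven} recently computed the cost of a vortex of any degree by a calibration. The exact solutions of the Frank equation known to us all come from reductions to an ODE. The main examples are the homogeneous disclinations of Dzyaloshinskii \cite{dz} (see also Contreras and Lamy \cite{cl}) and the spirals in an annulus \cite{lahm}. Closest to our approach is the work of Atherton \cite{ath}. He observed that a director field defines a quasiconformal structure in which its energy becomes a Dirichlet integral, and computed this structure for solutions of ODE type. As he points out, this does not linearize the problem, since the structure depends on the unknown.

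Here we show that the Frank equation is an integrable system for all values of the elastic constants, and we use this fact to describe the limits of minimizers.

\subsection{The problem}

Let $\Omega\subset\C$ be smooth, bounded, and simply connected, and set
\[
E_0(u)=\frac{K_1}2\int_\Omega(\dv u)^2+\frac{K_3}2\int_\Omega(\curl u)^2,\qquad
E_\ve(u)=E_0(u)+\frac1{4\ve^2}\int_\Omega(1-|u|^2)^2 .
\]
After rescaling the constants and replacing $u$ with $iu$ if needed, the anisotropic case is
\[
K_1=1+\delta,\quad K_3=1-\delta,\quad \delta=\frac{2k}{1+k^2},\quad
k=\frac{\sqrt{K_1}-\sqrt{K_3}}{\sqrt{K_1}+\sqrt{K_3}}\in(0,1).
\]
An {\it equilibrium} is a smooth critical point $u=e^{i\va}$ of $E_0$ among $\so$-valued maps. Since $2u_z=\dv u+i\curl u$, the energy density is $2|u_z|^2+2\delta\re(u_z^2)$. Varying the phase gives the Frank equation in the form
\begin{equation}\label{frank}
\va_{z\bar z}=\delta\,\im(u\,u_{zz}).
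\end{equation}
We allow $u$ to be a line field, that is, to be defined only up to sign. Degrees then lie in $\frac12\Z$. Our aim is to solve \eqref{frank}, and in particular to describe the limit of minimizers $u_\ve$ of $E_\ve$ with a smooth boundary datum $g:\partial\Omega\to\so$ of degree $-D<0$.

\subsection{The main results}

The central result is Theorem \ref{main}. To each equilibrium it associates a complex coordinate $w$, a quadratic differential $q\,dw^2$, and an angle $\chi$ such that
\begin{equation}\label{sg}
q_{\bar w}=0,\qquad \chi_{w\bar w}=2\im\big(qe^{-2i\chi}\big).
\end{equation}
Where $q\ne0$ we may choose $w$ so that $q=-1/16$, and \eqref{sg} becomes the elliptic sine-Gordon equation $\Delta(2\chi)=\sin2\chi$. The system \eqref{sg} expresses the flatness, for all $\lambda\ne0$, of
\begin{equation}\label{lax}
\A_\lambda=\begin{pmatrix}-\frac12{*d\chi}& e^{i\chi}dw-\lambda e^{-i\chi}d\bar w\\[2pt]
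\lambda^{-1}qe^{-i\chi}dw-\bar qe^{i\chi}d\bar w&\frac12{*d\chi}\end{pmatrix},
\end{equation}
where $*d\chi=i(\chi_{\bar w}d\bar w-\chi_wdw)$. The equilibrium is recovered from a linear equation:
\begin{equation}\label{rep}
dF=F\A_k,\quad F\in SL_2(\C),\qquad z=\frac{F_{12}}{F_{22}},\qquad u=\frac{\overline{F_{22}}}{F_{22}}.
\end{equation}
The elastic constants do not appear in \eqref{sg}. They only select the value $\lambda=k$, so one solution of \eqref{sg} produces equilibria for all anisotropies at once. The freedom in the choice of $F$ shows that \eqref{frank} is M\"obius invariant. This structure parallels the Hopf differential and the Lawson correspondence for surfaces of constant mean curvature; see Bobenko \cite{bob}.

It follows that every equilibrium is locally obtained from holomorphic data by solving linear problems (Theorem \ref{dpw}). There are also elementary equilibria depending on arbitrarily many parameters (Proposition \ref{sol}).

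Defects correspond to double poles of $q$ with explicit coefficients. For equilibria in the plane with finitely many defects, $q$ is rational. The problem of two defects is exactly equivalent to the second equation in \eqref{sg} with an explicit $q$ (Theorem \ref{sphere}).

We next classify the equilibria in the punctured plane that satisfy $|\nabla u|\le C/|z|$, with no assumption of minimality, stability, or symmetry (Theorem \ref{class}). All are logarithmic spirals, possibly degenerate, given by a quadrature. The delicate case is degree one, where we use the spectral parameter to vary the anisotropy. As a consequence, every equilibrium in an annulus with tangential or normal anchoring is rotationally symmetric (Corollary \ref{annulus}).

Finally, for every $\delta$, the limits of the minimizers $u_\ve$ are given by \eqref{rep} on the unit disc, with $q$ meromorphic and having exactly $D$ double poles (Theorem \ref{gl}). This is the anisotropic counterpart of the formula $f/|f|$. The compactness needed here follows from the tools of \cite{gms} and \cite{ven}; our contribution is the description of the limit. We do not obtain a closed formula for the positions of the vortices in terms of $g$.

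\section{Preliminaries}

In terms of the phase, the density of $E_0$ is $\frac12A(\va)\nabla\va\cdot\nabla\va$, where
\[
A(\va)=\begin{pmatrix}1-\delta\cos2\va&-\delta\sin2\va\\-\delta\sin2\va&1+\delta\cos2\va\end{pmatrix}.
\]
By the regularity theory for scalar problems \cite[Chapters 4 and 5]{lu}, Lipschitz weak solutions are smooth, and a gradient bound gives interior bounds on all derivatives. Minimizers satisfy an interior gradient bound in terms of their energy.

Write $z=re^{i\theta}$, $t=\ln r$, $\psi=\va-\theta$, and $K(\psi)=1+\delta\cos2\psi$. With gradients taken in $(t,\theta)$ and $\mathbf j=(0,1)$,
\begin{equation}\label{polar}
E_0(u)=\frac12\int A(\psi)(\nabla\psi+\mathbf j)\cdot(\nabla\psi+\mathbf j)\,dt\,d\theta .
\end{equation}
The term $A(\psi)\mathbf j\cdot\nabla\psi$ is a divergence, so $\psi$ is critical for the Lagrangian
\begin{equation}\label{lag}
\tfrac12A(\psi)\nabla\psi\cdot\nabla\psi+\tfrac12K(\psi).
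\end{equation}
Thus $0$-homogeneous equilibria satisfy $K(\psi)(\psi'^2-1)=c$. If the degree is $d\neq1$, then $\psi$ is unbounded, which forces $c>-K_3$. Hence $c$ is the unique solution $c_d$ of
\[
\frac1\pi\int_0^\pi\Big(\frac{K}{K+c_d}\Big)^{1/2}d\psi=\frac1{|d-1|}.
\]
We denote by $U_d=e^{i(\theta+\psi_d(\theta))}$ the solution with $\psi_d(0)=0$ \cite{dz}. The others are its rotated copies $e^{i\tau}U_d(e^{-i\tau}z)$. For $d=1$ we set $\psi_1=\pi/2$ and $c_1=-K_3$, so that $U_1$ is the pure bend vortex.

We will often use the following compactness property \cite{ab,aim}.

\smallskip\noindent{\bf(Q)} A sequence of uniformly quasiconformal homeomorphisms of $\C$ fixing two given points has a subsequence converging locally uniformly to a quasiconformal homeomorphism. On an open set where the Beltrami coefficients are bounded in $C^\infty_{loc}$, the convergence is smooth and the limit is a diffeomorphism.

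\begin{lemma}\label{unif}
Let $\mu:\C\to\so$ be a $2\pi i$-periodic function of $w=x+iy$ with bounded derivatives of all orders. For $|\lambda|<1$ there is a unique quasiconformal diffeomorphism $\xi$ of $\C$ with
\[
\xi_{\bar w}=\lambda\mu\,\xi_w,\qquad \xi(0)=0,\qquad \xi(w+2\pi i)=\xi(w)+2\pi i .
\]
All derivatives of $\xi$ and $\xi^{-1}$ of positive order are bounded, $\xi$ and its derivatives are holomorphic in $\lambda$, and $\ln\xi_w$ is periodic. If $\mu_y=0$, then $\xi_y=i$.
\end{lemma}
\begin{proof}
By \cite{ab}, there is a unique solution fixing $0$ and $2\pi i$, and it is holomorphic in $\lambda$. The map $\xi(\cdot+2\pi i)$ solves the same equation. It is therefore obtained from $\xi$ by an affine map without fixed points, and so equals $\xi+2\pi i$. The bounds follow by applying (Q) to the maps $\xi(\cdot+w_0)-\xi(w_0)$. They are locally uniform in $\lambda$, so the derivatives are holomorphic in $\lambda$. The winding number of $\xi_w$ over a period is continuous in $\lambda$ and vanishes at $\lambda=0$. Finally, if $\mu_y=0$, uniqueness shows that $\xi(w+is)-\xi(w)$ does not depend on $w$. Thus $\xi_y$ is constant, and equal to $i$.
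\end{proof}

The next lemma is a Liouville theorem in the spirit of Moser and Struwe \cite{ms}.

\begin{lemma}\label{wave}
Let $V$ be smooth and $\pi$-periodic. Let $v:\R^2\to\R$ be a smooth critical point of $\int\frac12A(v)\nabla v\cdot\nabla v+V(v)$ with bounded gradient and $v(x,y+2\pi)=v(x,y)+2\pi n$, where $n\in\frac12\Z$. If $n\ne0$ or $V=0$, then $v$ is a function of $\kappa x+ny$ for some $\kappa\in\R$.
\end{lemma}
\begin{proof}
Given $\kappa$, let $\mathbf e=(\kappa,n)$. There are a constant $c$ and a function $P$ such that
\[
P'>0,\quad P(0)=0,\quad P(\sigma+\pi)=P(\sigma)+\pi,\quad \tfrac12P'^2A(P)\mathbf e\cdot\mathbf e=V(P)+c .
\]
Indeed, if $\mathbf e\neq0$, the time needed for $P$ to advance by $\pi$ decreases from $\infty$ to $0$ as $c$ runs over $(-\min V,\infty)$. If $\mathbf e=0$, then $V=0$ and we take $P(\sigma)=\sigma$.

Write $v=P(\sigma)$ and $\sigma=\kappa x+ny+s$. Then $s$ is periodic in $y$, and $|s-(v(x,0)-\kappa x)|\le C$ with $C$ independent of $\kappa$. With $B=P'^2A(P)$, the Lagrangian equals
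\[
\tfrac12B(\sigma)\nabla s\cdot\nabla s+B(\sigma)\mathbf e\cdot\nabla\sigma-c,
\]
and the middle term is a divergence. Hence $\dv(B\nabla s)=\frac12B'\nabla s\cdot\nabla s$. For large $N$, the functions $e^{\pm Ns}$ are therefore subsolutions of the uniformly elliptic operator $\dv(B\nabla\,\cdot)$.

Let $\kappa_R$ be the slope of the chord of $v(\cdot,0)$ over $[-R,R]$. The maximum principle for the corresponding $s$ gives $|v(x,0)-v(0,0)-\kappa_Rx|\le4C$ for $|x|\le R$. The slopes are bounded. If $\kappa$ is one of their limit points as $R\to\infty$, the corresponding $s$ is bounded. A bounded subsolution on the infinite cylinder is constant, by the Caccioppoli inequality. So $s$ is constant.
\end{proof}

\section{A Lax pair for the Frank equation}

Given a smooth $u=e^{i\va}$, set
\begin{equation}\label{forms}
\eta=\bar u\,dz,\qquad \omega=\frac{\eta+k\bar\eta}{1-k^2},\qquad \Phi=-k\,(uu_{zz}-ik\va_{z\bar z}),
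\end{equation}
so that $\eta=\omega-k\bar\omega$. We give the domain of $u$ the complex structure in which $\omega$ has type $(1,0)$. This is the structure considered in \cite{ath}, and its local coordinates solve $w_{\bar z}=ku^2w_z$. The {\it data} $(q,\chi)$ of $u$ are defined by
\[
\omega=e^{\rho+i\chi}dw\quad(\rho,\chi\text{ real}),\qquad q\,dw^2=\Phi\,\omega^2 .
\]
For a line field, $\chi$ is defined modulo $\pi$. A change of coordinate $w=w(\tilde w)$ replaces $(q,\chi)$ with $(qw'^2,\chi+\arg w')$ and preserves \eqref{sg}. From $dz=u(\omega-k\bar\omega)$ we also have
\begin{equation}\label{ufromz}
\va=\arg z_w-\chi,\qquad u^2=-\frac{z_{\bar w}}{k\,\overline{z_w}} .
\end{equation}

\begin{theo}\label{main}
\begin{enumerate}
\item The data of an equilibrium solve \eqref{sg}.
\item Let $(q,\chi)$ solve \eqref{sg} in a simply connected domain. Then $\A_\lambda$ is flat for all $\lambda\ne0$. For every $k\in(0,1)$ and every solution $F$ in \eqref{rep}, the map $z$ is an orientation preserving local diffeomorphism into $\widehat\C$. Where $z\ne\infty$, $u$ is, as a function of $z$, an equilibrium with anisotropy $k$ and data $(q,\chi)$.
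\item Every equilibrium is given by \eqref{rep} in terms of its data. The equilibria with given data form a single orbit under the action $(z,u)\mapsto(m(z),\,u\,m'(z)/|m'(z)|)$ of the M\"obius maps $m$.
\end{enumerate}
\end{theo}

The proof rests on two computations.

\begin{lemma}\label{flat}
Let $\alpha$ be a real $1$-form, $\omega=e^{\rho+i\chi}dw$, and $\omega^*=qe^{-\rho-i\chi}dw$, with $\rho,\chi$ real and $q$ complex smooth functions. Set
\begin{equation}\label{shape}
\mathcal B_\lambda=\begin{pmatrix}-\alpha/2&\omega-\lambda\bar\omega\\ \lambda^{-1}\omega^*-\overline{\omega^*}&\alpha/2\end{pmatrix}.
\end{equation}
The following are equivalent: (i) $d\mathcal B_\lambda+\mathcal B_\lambda\wedge\mathcal B_\lambda=0$ for one $\lambda\in(0,1)$; (ii) the same holds for all $\lambda\ne0$; (iii) $\alpha=d\rho+*d\chi$ and \eqref{sg} holds. In this case, $dF=F\mathcal B_\lambda$ if and only if $F\diag(e^{\rho/2},e^{-\rho/2})$ solves the same equation with $\A_\lambda$.
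\end{lemma}
\begin{proof}
Put $X=d\omega-\alpha\wedge\omega$ and $X^*=d\omega^*+\alpha\wedge\omega^*$. The off-diagonal entries of the curvature are $X-\lambda\bar X$ and $\lambda^{-1}X^*-\overline{X^*}$. Since $\omega\wedge\omega^*=0$, its first diagonal entry is
\[
-\tfrac12d\alpha-\omega\wedge\overline{\omega^*}-\bar\omega\wedge\omega^*=-\tfrac12d\alpha+2i\im(qe^{-2i\chi})\,dw\wedge d\bar w .
\]
So (i) and (ii) both mean that this entry, $X$, and $X^*$ vanish. As $\alpha$ is real, $X=0$ is equivalent to $\alpha=d\rho+*d\chi$. Given this, $X^*=0$ is equivalent to $q_{\bar w}=0$, and $d\alpha=2i\chi_{w\bar w}\,dw\wedge d\bar w$. The last assertion is a direct check.
\end{proof}

\begin{lemma}\label{frame}
Let $u=e^{i\va}$ and a complex function $\gamma$ be smooth functions of $z$, and let
\begin{equation}\label{Fu}
F=\begin{pmatrix}1&z\\0&1\end{pmatrix}\begin{pmatrix}u^{1/2}&0\\0&u^{-1/2}\end{pmatrix}\begin{pmatrix}1&0\\\gamma&1\end{pmatrix}.
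\end{equation}
Then $F^{-1}dF$ has the form $\mathcal B_k$ if and only if $\gamma=-u_z$ and $u$ solves \eqref{frank}. In this case $\omega$ is given by \eqref{forms} and $\omega^*=\Phi\omega$.
\end{lemma}
\begin{proof}
We have
\[
F^{-1}dF=\begin{pmatrix}\frac i2d\va+\gamma\eta&\eta\\ \beta&-\frac i2d\va-\gamma\eta\end{pmatrix},\qquad \beta=d\gamma-i\gamma\,d\va-\gamma^2\eta .
\]
The upper right entry determines $\omega$ as in \eqref{forms}. The diagonal is real exactly when $\gamma\bar u=-i\va_z$, that is, when $\gamma=-u_z$. In that case
\[
\beta=-u_{zz}\,dz-(u_{z\bar z}-\bar uu_zu_{\bar z})\,d\bar z=-uu_{zz}\,\eta-i\va_{z\bar z}\,\bar\eta .
\]
Substituting $\eta=\omega-k\bar\omega$, we obtain
\[
\beta=k^{-1}\Phi\omega-\overline{\Phi\omega}+i(1+k^2)\big[\delta\im(uu_{zz})-\va_{z\bar z}\big]\bar\omega .
\]
If $\beta=k^{-1}\omega^*-\overline{\omega^*}$, the $(1,0)$ parts give $\omega^*=\Phi\omega$. The $(0,1)$ parts then agree exactly when the bracket vanishes.
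\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$ be an equilibrium and take $\gamma=-u_z$ in \eqref{Fu}. The form $F^{-1}dF$ is flat, and by Lemma \ref{frame} it has the form $\mathcal B_k$. Lemma \ref{flat} gives item 1. Multiplying $F$ on the right by a positive diagonal matrix does not change the two ratios in \eqref{rep}. Hence $u$ is given by \eqref{rep}.

Conversely, let $(q,\chi)$ and $F$ be as in item 2; flatness follows from Lemma \ref{flat}. Where $F_{22}\neq0$, multiply $F$ on the right by a positive diagonal matrix of determinant one so that $|F_{22}|=1$. Then $F^{-1}dF$ has the form $\mathcal B_k$, with the same $q$ and $\chi$. Moreover, $F$ factors as in \eqref{Fu}, with $z,u$ as in \eqref{rep} and $\gamma=F_{21}/F_{22}$. Thus $\bar u\,dz=\omega-k\bar\omega$, and $z$ is an orientation preserving local diffeomorphism because $k<1$. By Lemma \ref{frame}, $u$ is an equilibrium with data $(q,\chi)$.

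Two solutions $F$ differ by a constant left factor in $SL_2(\C)$, which acts on $(z,u)$ as stated in item 3. Such a factor also reduces the points where $F_{22}=0$ to the case already treated.
\end{proof}

\begin{rema}
The correspondence preserves stability. Differentiating $E_0(ue^{i\tau h})$ twice, for $h$ with compact support, and integrating by parts gives
\[
\int\big(A(\va)\nabla h\cdot\nabla h+8\delta\re(uu_{zz})h^2\big)\,d^2z=\sqrt{K_1K_3}\int\big(|\nabla_wh|^2-16\re(qe^{-2i\chi})h^2\big)\,d^2w .
\]
The last integral is the second variation for the equation $\Delta\chi=8\im(qe^{-2i\chi})$.
\end{rema}

\section{The general solution. Elementary solutions}

In this section we transfer two classical constructions to the Frank equation. Put $\lambda=-\zeta^2$ and $J=\diag(1,-1)$. Conjugation by $\diag(\zeta,1)$ turns \eqref{shape} into
\begin{equation}\label{real}
\zeta^{-1}\Xi-\frac\alpha2J+\zeta\,\overline\Xi,\qquad \Xi=\begin{pmatrix}0&\omega\\-\omega^*&0\end{pmatrix}.
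\end{equation}
This form is real for $|\zeta|=1$. It is also {\it twisted}: replacing $\zeta$ with $-\zeta$ conjugates it by $J$. Suppose that $\widetilde F^{-1}d\widetilde F$ has the form \eqref{real} with $\omega\ne0$. By Lemma \ref{flat} and Theorem \ref{main}, the map
\begin{equation}\label{sym}
z=\widetilde F_{12}/\widetilde F_{22}\quad\text{at }\zeta=i\sqrt k
\end{equation}
then defines an equilibrium through the second formula in \eqref{ufromz}.

The first construction is due to Dorfmeister, Pedit, and Wu \cite{dpw}. By a loop we mean a twisted map $\so\to SL_2(\C)$ with absolutely convergent Fourier series.

\begin{theo}\label{dpw}
Let $f_1,f_2$ be holomorphic near $0$, with $f_1(0)\ne0$, and let
\[
dX_-=\zeta^{-1}X_-\begin{pmatrix}0&f_1\\f_2&0\end{pmatrix}dw,\qquad X_-(0)=I .
\]
For small $w$ there is a unique loop $X_+$ near $I$, holomorphic in $|\zeta|<1$ and unitary at $\zeta=0$, such that $\widetilde F=X_-X_+^{-1}$ is real on $|\zeta|=1$. Formula \eqref{sym} defines an equilibrium. Every equilibrium is locally of this form, up to a M\"obius map.
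\end{theo}

Note that the condition on $X_+$ is the linear Riemann-Hilbert problem $X_+=\overline{X_+}\,\overline{X_-}^{\,-1}X_-$.

\begin{proof}
The Lie algebra of the loop group is the direct sum of its real elements and of those that are holomorphic in the disc with imaginary constant term. The inverse function theorem gives the factorization. The form $\widetilde F^{-1}d\widetilde F$ is real and twisted. It extends meromorphically to the disc, with only a simple pole at $0$, whose residue has type $(1,0)$ and nonzero upper right entry. So it has the form \eqref{real}.

Conversely, given an equilibrium, integrate \eqref{real} with $\widetilde F(0)=I$. By the inverse function theorem again, $\widetilde F=X_-X_+^{-1}$, with $X_+$ holomorphic in the disc, $X_-$ holomorphic outside it, and $X_-=I$ at $\zeta=\infty$. The form $X_-^{-1}dX_-$ contains only negative powers of $\zeta$. Being the gauge transform of \eqref{real} by $X_+$, it equals $\zeta^{-1}\Xi_0$, where $\Xi_0$ is off-diagonal, of type $(1,0)$, and has nonzero upper right entry. Flatness makes $\Xi_0$ closed, hence holomorphic. Finally, multiplying $\widetilde F$ on the right by a positive diagonal matrix makes $X_+$ unitary at $0$ and does not affect \eqref{sym}.
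\end{proof}

The second construction follows the direct method for multisolitons \cite{date}.

\begin{prop}\label{sol}
Let $\zeta_1,\dots,\zeta_{2n}\in\so$ be distinct with positive real parts, and let $s_1,\dots,s_{2n}\in\R$. For $w$ in a dense open subset of $\C$, the linear conditions
\[
\phi(\zeta)=e^{w/\zeta+\zeta\bar w}\sum_{|l|\le n}p_l(w)\zeta^l,\qquad \phi(\zeta_j)=s_j\,\phi(-\zeta_j),\quad 1\le j\le 2n,
\]
determine $\phi$ up to a factor, and $z=\phi(i\sqrt k)/\phi(-i\sqrt k)$ defines an equilibrium.
\end{prop}
\begin{proof}
As $w\to+\infty$, the conditions tend to the requirement that the Laurent polynomial vanish at each $\zeta_j$. That system has a one-dimensional space of solutions, spanned by one with $p_{\pm n}\ne0$. By Cramer's rule and analyticity, our system has the same property on a dense open set. We may take $\phi$ real on $|\zeta|=1$. Define $\phi^*$ in the same way with $-s_j$ in place of $s_j$, and set
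\[
\widetilde F=\begin{pmatrix}\phi^*(\zeta)&\phi(\zeta)\\-\phi^*(-\zeta)&\phi(-\zeta)\end{pmatrix}.
\]
At $\pm\zeta_j$ the rows satisfy a linear relation that does not depend on $w$. The determinant is a Laurent polynomial with extreme exponents $\pm2n$, so these $4n$ points are its only zeros and they are simple. It follows that $\widetilde F^{-1}d\widetilde F$ is holomorphic for $\zeta\ne0$. It is twisted and real on the circle. Near $\zeta=0$ it equals $\zeta^{-1}Q\,dw+O(1)$, with $Q$ conjugate to $J$. Its traceless part therefore has the form \eqref{real} with $\omega\ne0$. The trace is removed by a scalar factor in $\widetilde F$, which does not affect \eqref{sym}.
\end{proof}

\section{Defects and double poles}

An equilibrium has a {\it standard defect} of degree $d$ at $a$ if $|\nabla u|\le C/|z-a|$ near $a$ and every limit of $u(a+r\,\cdot)$ as $r\to0$ is a rotated copy of $\pm U_d$. For $d\neq1$, the second condition just says that the degree is $d$ and $ru_r\to0$. The notion is M\"obius invariant, so it also makes sense at $a=\infty$. Set
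\[
\varrho_d=-\frac{\delta c_d}8\left(\frac1{2\pi}\int_0^{2\pi}\frac{d\theta}{K(\psi_d(\theta))}\right)^2 .
\]
Let $W$ be a local coordinate vanishing at a point $b$ of a Riemann surface, and put $w=\ln W=x+iy$. A solution of \eqref{sg} has a {\it standard end} of degree $d$ at $b$ if, in the coordinate $w$ and uniformly as $x\to-\infty$,
\begin{equation}\label{end}
q\to\varrho_d,\qquad \nabla\chi=O(1),\qquad \chi_x\to0,\qquad \chi(w+2\pi i)=\chi(w)+2\pi(1-d).
\end{equation}
When $d=1$ we also require $e^{2i\chi}\to-1$. Note that $q\,dw^2=(\varrho_d+o(1))\,dW^2/W^2$.

\begin{theo}\label{sphere}
Let $n\ge3$ and $d_1,\dots,d_n\in\frac12\Z$, with $\sum d_j=2$.
\begin{enumerate}
\item Let $u$ be an equilibrium in $\widehat\C\setminus\{a_1,\dots,a_n\}$ with standard defects of degrees $d_j$. Then its data are defined on a sphere with $n$ punctures and have standard ends of degrees $d_j$. In particular, $q$ is rational.
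\item Conversely, such data come from such an equilibrium if and only if an associated element $S$ of a complex vector space of dimension $n-3$ vanishes.
\item Fix $a_1\ne a_2$ in $\C$ and $a_3=\infty$. The line fields as in item 1 are in bijection with the solutions $\chi$ (modulo $\pi$) of \eqref{sg} in $\C\setminus\{0,1\}$ with standard ends of degrees $d_1,d_2,d_3$ at $0,1,\infty$, where
\[
q(w)=\frac{\varrho_{d_1}}{w^2}+\frac{\varrho_{d_2}}{(w-1)^2}+\frac{\varrho_{d_3}-\varrho_{d_1}-\varrho_{d_2}}{w(w-1)} .
\]
\end{enumerate}
\end{theo}

We first treat the model defects.

\begin{lemma}\label{model}
The data of $U_d$ are defined on $\C/2\pi i\Z$. They satisfy $q\equiv\varrho_d$, $\chi_x\equiv0$, and $\chi(w+2\pi i)=\chi(w)+2\pi(1-d)$. For $d=1$, $\chi\equiv-\pi/2$.
\end{lemma}
\begin{proof}
With $\psi=\psi_d$, we have
\[
(1-k^2)\,\omega=r(e^{-i\psi}+ke^{i\psi})(dt+ih\,d\theta),\qquad h=\frac{1-k^2-2ik\sin2\psi}{(1+k^2)K(\psi)} .
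\]
Since $\psi'$ is an even $\pi$-periodic function of $\psi$, the mean $\ell$ of $h$ over $[0,2\pi]$ is real and positive. We may thus take $w=\ell^{-1}(t+i\int_0^\theta h)$. Then $y$ is an increasing function of $\theta$, and $\chi=-\psi+\arg(1+ke^{2i\psi})$. This proves the claims on $\chi$. By dilation invariance $q_x=0$, so $q$ is constant. At $\theta=0$ we have $\sin2\psi=\psi''=0$, and therefore
\[
\Phi=-\frac{k\,c_d\,e^{2i\psi}}{4r^2K(\psi)},\qquad \omega^2=\frac{\ell^2r^2e^{-2i\psi}(1+k^2)K(\psi)}{(1-k^2)^2}\,dw^2 .
\]
Their product is $\varrho_d\,dw^2$.
\end{proof}

Given $(q,\chi)$, the form $e^{i\chi}dw-ke^{-i\chi}d\bar w$ defines a second complex structure. Its Beltrami coefficient has modulus $k$, so it extends across punctures. The map $z$ in \eqref{rep} is locally conformal for this structure and is determined up to M\"obius maps. If $\xi$ is a coordinate for the second structure, the Schwarzian derivative $\{z,\xi\}$ is thus single-valued and holomorphic away from the punctures.

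\begin{lemma}\label{ends}
\begin{enumerate}
\item The data of an equilibrium have a standard end of degree $d$ at each standard defect of degree $d$.
\item At a standard end of degree $d$ located at $\xi=0$, we have $\xi^2\{z,\xi\}\to0$. If $z=\xi$, then $u$ has a standard defect of degree $d$ at $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $a=0$, and let $W$ be a quasiconformal map of $\C$ with $W(0)=0$ and Beltrami coefficient $ku^2$ near $0$. Let $r_m\to0$. Along a subsequence, $u(r_m\cdot)$ converges smoothly in $\C\setminus\{0\}$ to a rotated copy of $\pm U_d$. By (Q), $W(r_m\cdot)/W(r_m)$ converges smoothly to a uniformizing map for that limit. Hence the translates of $(q,\chi)$ by $\ln W(r_m)$ converge smoothly to a translate of the data in Lemma \ref{model}. The function $\ln|W(r)|$ is continuous and tends to $-\infty$ as $r\to0$, so the end is standard.

2. Let $x_m\to-\infty$. By \eqref{sg} and \eqref{end}, a subsequence of $\chi(\cdot+x_m)$ converges smoothly, modulo $2\pi$, to a function of $y$ solving $\chi''=-8\varrho_d\sin2\chi$. If $d\ne1$, this is a rotating pendulum with prescribed rotation speed. The time it needs to advance by $\pi$ is strictly decreasing in its energy, so it is unique up to translation. In all cases, then, the limit is a translate of the data of $U_d$.

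By (Q), we may assume that $\xi(\cdot+x_m)/\xi(x_m)$ converges smoothly. The limit is a constant multiple of the physical coordinate of $U_d$. The translated frames $F$, normalized to equal $I$ at a base point, converge too. By Theorem \ref{main}, the limit of the corresponding maps $z$ is a M\"obius function of that same coordinate. The quantity $\xi^2\{z,\xi\}$ is unchanged by these normalizations, so it tends to $0$. If $z=\xi$, then \eqref{ufromz} shows that $u^2$ is single-valued and that its rescalings converge smoothly, along subsequences, to the squares of rotated copies of $U_d$. This also gives the gradient bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
Item 1 follows by solving $w_{\bar z}=ku^2w_z$ on $\widehat\C$ and applying Lemma \ref{ends}.

For item 2, let $\xi:\widehat\C\to\widehat\C$ uniformize the second structure and set $S=\{z,\xi\}\,d\xi^2$. By Lemma \ref{ends}, $S$ has at most simple poles at the $n$ punctures. Such quadratic differentials form a space of dimension $n-3$. If $S=0$, we may choose $F$ so that $z=\xi$, and $u$ is the required equilibrium. If the data come from an equilibrium on the sphere, then $z$ is a M\"obius function of $\xi$, so $S=0$.

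When $n=3$, $S$ vanishes automatically. The punctures can be placed at $0,1,\infty$, and $q$ is then determined by its three leading coefficients. A M\"obius map is determined by its values at three points, so Theorem \ref{main} gives the bijection.
\end{proof}

\section{Classification of point defects}

We now drop the assumption that the defect is standard. The next theorem determines all possible blow-ups at a singular point $a$ where $|\nabla u|\le C/|z-a|$.

\begin{theo}\label{class}
Let $u$ be an equilibrium in $\C\setminus\{0\}$, of degree $d\in\frac12\Z$, with $|\nabla u|\le C/|z|$. Then $\va=\theta+\Psi(\mathbf e\cdot(\ln r,\theta))$, where $\mathbf e=(\kappa,1)$ for some $\kappa\in\R$ if $d\neq1$, and $\mathbf e=(1,0)$ if $d=1$. For some constant $c$,
\[
\big(A(\Psi)\mathbf e\cdot\mathbf e\big)\,\Psi'^2=K(\Psi)+c .
\]
\end{theo}
\begin{proof}
The ODE is the first integral of \eqref{lag}. When $d\ne1$, the theorem follows from Lemma \ref{wave} with $V=K/2$ and $n=d-1$. Let now $d=1$, where that lemma does not apply. We must show that $\psi_\theta=0$.

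\smallskip\noindent{\it Step 1. The data.} In the variable $\ln z$, the Beltrami coefficient of $w$ is $ke^{2i\psi}$. By Lemma \ref{unif} and \eqref{ufromz}, the data are defined on $\C/2\pi i\Z$, $\chi$ is periodic, and its derivatives of positive order are bounded. Since $|\Phi|\le C/r^2$ and $|\omega|\le Cr|dw|$, the function $q$ is bounded, hence constant.

For $\lambda\in\D$, let $\xi=\xi^\lambda$ be given by Lemma \ref{unif} with $\mu=-e^{-2i\chi}$. Then $\xi^k=\ln z+\text{const}$ and $\psi=\arg\xi^k_w-\chi$. If $\chi_y=0$, then $\xi^k_y=i$ and so $\psi_\theta=0$. It therefore suffices to prove that $\chi_y=0$. If $q=0$, then $\chi$ is harmonic and periodic with bounded gradient, and this is clear. We assume from now on that $q\ne0$.

\smallskip\noindent{\it Step 2. The monodromy.} Let $0<|\lambda|<1$ and $\sigma=i\chi-\ln\xi_w$. The upper right entry of $\A_\lambda$ is $e^\sigma d\xi$, and flatness gives $(d\sigma-*d\chi)\wedge d\xi=0$. Write $d\sigma-*d\chi=-2\gamma\,d\xi$. If $dF=F\A_\lambda$ and
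\[
G=\begin{pmatrix}e^{\sigma/2}&0\\0&e^{-\sigma/2}\end{pmatrix}\begin{pmatrix}1&0\\\gamma&1\end{pmatrix},
\]
then $(FG)^{-1}d(FG)$ has zero diagonal and upper right entry $d\xi$. By flatness, its lower left entry is $T\,d\xi$ with $T$ holomorphic in $\xi$. Explicitly,
\[
T=\frac{q}{\lambda\,\xi_w^2}+\frac{\gamma_w}{\xi_w}+\gamma^2 .
\]
This is bounded, so it depends only on $\lambda$. The function $f(\lambda)=4T$ is holomorphic in $\D$ except for a simple pole at $0$. The entries of the second column of $FG$ solve $Y_{\xi\xi}=TY$, so $\{F_{12}/F_{22},\xi\}=-2T$. At $\lambda=k$ this Schwarzian is $\{e^\xi,\xi\}=-1/2$, and thus
\begin{equation}\label{fk}
f(k)=1 .
\end{equation}
The monodromy $M=F(w)^{-1}F(w+2\pi i)$ is holomorphic in $\lambda\in\C\setminus\{0\}$. Since $G$ is periodic,
\begin{equation}\label{mono}
\tr M=2\cos\pi\sqrt f,\qquad M_{12}=2ie^\sigma\,\frac{\sin\pi\sqrt f}{\sqrt f}\qquad(0<|\lambda|<1).
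\end{equation}
By \eqref{real}, both $\tr M$ and $\zeta^{-1}M_{12}$ are real when $\lambda=-\zeta^2\in\so$.

\smallskip\noindent{\it Step 3. The case where $f$ has a zero $\lambda=k_1e^{2i\tau}$, $0<k_1<1$.} The pair $(e^{-2i\tau}q,\chi-\tau)$ also solves \eqref{sg}. Its connection at $k_1$ is conjugate to $\A_\lambda$ by a constant diagonal matrix. Theorem \ref{main} produces from it an equilibrium $(z_1,e^{i\va_1})$ with the {\it new} anisotropy $k_1$. As $T=0$, we may take $z_1=\xi$. This equilibrium is defined in the whole plane, and its phase $\va_1=\im\ln\xi_w-\chi+\tau$ is $2\pi i$-periodic with bounded gradient. By Lemma \ref{wave} with $V=0$ and $n=0$, $\va_1$ does not depend on $\im z_1$. The inverse map $z_1\mapsto w$ has Beltrami coefficient $k_1e^{2i\va_1}$, so by Lemma \ref{unif} it commutes with vertical translations. Hence $\xi_w$ and $\va_1$ do not depend on $y$, and neither does $\chi$.

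\smallskip\noindent{\it Step 4. The case where $f$ has no zero.} We first extend $f$ continuously to $\so$. At a point of $\so$, the cluster set of $f$ is connected, and by \eqref{mono} its finite points lie in a level set of the entire function $s\mapsto\cos\pi\sqrt s$. It is thus a single point. This point is finite, because the preimage of a small disc under that function has only bounded components.

The set $\Gamma=f(\so)$ is compact and connected. Since $\tr M$ is real on $\so$, $\Gamma$ is contained in
\[
\mathcal T=\R\cup\bigcup_{n\ge1}\{(n+is)^2;\ s\in\R\},
\]
the union of $\R$ and of disjoint parabolas crossing it at the points $n^2$. The complement of $\mathcal T$ is dense and has no bounded component, so $\C\setminus\Gamma$ is dense and connected. By the argument principle, $f$ takes every value in $\C\setminus\Gamma$ exactly once in $\D$. In particular, $0\in\Gamma$.

On the other hand, $1\notin\Gamma$. Otherwise, by \eqref{fk} and the open mapping theorem, a nonempty open set of values would be taken both near $k$ and near $\so$. The component of $\mathcal T\setminus\{1\}$ containing $0$ is $(-\infty,1)$, so $\Gamma\subset(-\infty,1)$.

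Consequently, $\sin(\pi\sqrt f)/\sqrt f$ is real and nonzero on $\so$. Fix $w$. By \eqref{mono}, the holomorphic function $\lambda\mapsto e^\sigma$ is continuous on $\overline\D$ and satisfies $e^\sigma=\lambda\,\overline{e^\sigma}$ on $\so$. Its value at $0$ is $e^{i\chi}$. Comparing Fourier coefficients, we find that
\[
e^\sigma=e^{i\chi}+\lambda e^{-i\chi}.
\]
As $e^\sigma d\xi=e^{i\chi}dw-\lambda e^{-i\chi}d\bar w$, this means that $\xi_y=i$. Therefore $1/\xi_w=1+\lambda e^{-2i\chi}$ does not depend on $y$, and $\chi_y=0$.
\end{proof}

The last step is modeled on the comb mappings of Marchenko and Ostrovskii \cite{mo}. For a related use of spectral data to prove rotational symmetry, see Hauswirth, Kilian, and Schmidt \cite{hks}.

\begin{coro}\label{annulus}
Let $u$ be an equilibrium between two concentric circles, of class $C^1$ up to the boundary. Suppose that on each circle $u$ is either everywhere tangent or everywhere normal. Then $\va-\theta$ depends only on $r$. Between two nested circles that are not concentric, the equilibria with these boundary conditions are the M\"obius images of such fields.
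\end{coro}
\begin{proof}
The degree is one. On a boundary circle $t=t_0$, $\psi$ equals a constant $\psi_0\in\frac\pi2\Z$. The reflection $(t,\psi)\mapsto(2t_0-t,2\psi_0-\psi)$ preserves \eqref{lag} and extends $\psi$ as a $C^1$ weak solution. Repeated reflections give an equilibrium to which Theorem \ref{class} applies. The last assertion follows from M\"obius invariance.
\end{proof}

\section{The limits of minimizers}

In this section $u_\ve$ minimizes $E_\ve$ with boundary datum $g$ of degree $-D<0$, and $\delta\in(0,1)$ is arbitrary.

\begin{theo}\label{gl}
Along a subsequence of any sequence $\ve\to0$, we have $u_\ve\to u_*$ in $H^1_{loc}(\Omega\setminus\{a_1,\dots,a_D\})$. Here $u_*$ is an equilibrium with trace $g$ and a standard defect of degree $-1$ at each of $D$ distinct points $a_j\in\Omega$. Moreover, there exist:
\begin{enumerate}
\item a meromorphic function $q$ in $\D$ with exactly $D$ poles $b_j$, each double and with leading coefficient $\varrho_{-1}<0$;
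\item a solution $\chi$ of \eqref{sg} with standard ends of degree $-1$ at the $b_j$;
\item a solution $F$ of $dF=F\A_k$, single-valued up to sign,
\end{enumerate}
such that $F_{12}/F_{22}$ extends to a quasiconformal map of $\D$ onto $\Omega$ sending $b_j$ to $a_j$, and
\[
u_*\big(F_{12}/F_{22}\big)=\overline{F_{22}}/F_{22}.
\]
\end{theo}

We use the following results of \cite{gms}, which hold for every $\delta$. First, $|u_\ve|+\ve|\nabla u_\ve|\le C$, and along a subsequence $|u_\ve|\ge1/2$ outside a bounded number of disjoint bad discs of radius $C\ve$ (Lemmas 4.7 and 5.1 there). Second, $\Pi_\ve=\ve^{-2}\int_\Omega(1-|u_\ve|^2)^2$ is bounded if $\Omega$ is strictly star-shaped (Lemma 4.6). Third, let $\Omega_\ve$ be $\Omega$ minus the bad discs and $v_\ve=u_\ve/|u_\ve|$. By Lemma 12.5 and the $H^2$ and Gagliardo-Nirenberg estimates in its proof,
\begin{equation}\label{gms}
\begin{gathered}
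E_0(v_\ve,\Omega_\ve)\le E_0(u_\ve,\Omega)+C(1+\Pi_\ve),\\
\int_\Omega\big|1-|u_\ve|^2\big|\,\big(|\nabla u_\ve|^2+|D^2u_\ve|\big)\le C(1+\Pi_\ve).
\end{gathered}
\end{equation}
We also need the calibration of Venkatraman \cite{ven}, in the following form. Note that $c_{-1}>0$. Set $\nu(\psi)=(1+c_{-1}/K(\psi))^{1/2}-1>0$, and let $C_\delta$ be the energy of $U_{-1}$ per unit of $\ln r$.

\begin{lemma}\label{cal}
Let $v=e^{i(\theta+\psi)}$ be an $H^1$ map of degree $d$ in $\{r_1<r<r_2\}$. Then
\[
E_0(v)=\Lambda(d)\ln\frac{r_2}{r_1}+R(v)+O(1),\qquad R(v)=\frac12\int A(\psi)(\nabla\va+\nu\mathbf j)\cdot(\nabla\va+\nu\mathbf j)\,dt\,d\theta,
\]
with $O(1)$ bounded in terms of $\delta$. Here $\Lambda(-1)=C_\delta$, and $\Lambda(d)>|d|C_\delta$ for $d\le-2$.
\end{lemma}
\begin{proof}
Since $K\nu+\frac12K\nu^2=\frac12c_{-1}$, the integrands of \eqref{polar} and of $R$ differ by
\[
\delta\nu\sin2\psi\,\psi_t-K\nu\,\psi_\theta-\tfrac12c_{-1}.
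\]
The first term is the $t$-derivative of a periodic function of $\psi$. This gives the identity, with $\Lambda(d)=(1-d)\int_0^{2\pi}K\nu\,d\psi-\pi c_{-1}$. As $R(U_{-1})=0$, we have $\Lambda(-1)=C_\delta$. The last claim holds because $\Lambda$ is affine and $\Lambda(0)=-\frac12\int_0^{2\pi}K\nu^2\,d\psi<0$.
\end{proof}

The same identity shows that $U_{-1}$ is minimizing in every annulus. This conflicts with the third assertion of \cite[Theorem 1.1]{cl}, which we do not use.

\begin{proof}[Proof of Theorem \ref{gl}]
{\it Step 1. Energy bounds.} Gluing $D$ copies of $U_{-1}$, cut off at scale $\ve$, gives
\begin{equation}\label{upper}
E_\ve(u_\ve)\le DC_\delta\ln(1/\ve)+C .
\end{equation}
Extend $u_\ve$ to a disc $B\supset\overline\Omega$ by a fixed smooth $\so$-valued map. Along a subsequence, the bad discs converge to distinct points $a_j\in\overline\Omega$, around which $v_\ve$ has fixed degrees $d_j$, with $\sum d_j=-D$. Write $d^-=\max(-d,0)$.

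Let $r>0$ be small. As in \cite{jer,san}, dilate the bad discs near $a_j$ at a common rate, merging them when they meet, until their radii add up to $r/4$. This produces a bounded number of disjoint annuli, and at each stage the values of $d^-$ on the discs add up to at least $d_j^-$. By Lemma \ref{cal}, for small $\ve$,
\begin{equation}\label{lower}
E_0\big(v_\ve,\,B_r(a_j)\setminus\text{bad discs}\big)\ge C_\delta\,d_j^-\ln(r/\ve)-C,
\end{equation}
with $C$ independent of $r$. If the domain is a disc, \eqref{gms} and \eqref{lower} show that the minimal energy is at least $DC_\delta\ln(1/\ve)-C$. Applying this in $B$, we get $E_{2\ve}(u_\ve,B)\ge DC_\delta\ln(1/\ve)-C$. Subtracting from \eqref{upper}, as in \cite{dpf}, shows that $\Pi_\ve$ is bounded for every $\Omega$.

\smallskip\noindent{\it Step 2. The singular points.} By \eqref{gms}--\eqref{lower}, $\sum d_j^-=D$, so all $d_j\le0$, and
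\[
E_0\big(v_\ve,\,B\setminus\textstyle\bigcup_jB_r(a_j)\big)\le DC_\delta\ln(1/r)+C .
\]
A subsequence of $v_\ve$ thus converges weakly in $H^1$, away from the $a_j$, to a map $u_*$ satisfying the same bound. Apply Lemma \ref{cal} to $u_*$ around the points with $d_j<0$ and let $r\to0$. We find that each of these degrees equals $-1$ and that $R(u_*)$ is finite in a punctured disc around each such point. We label these points $a_1,\dots,a_D$. None lies on $\partial\Omega$. Otherwise $\nabla_{t,\theta}\va$ would tend to $0$ in a sector outside $\Omega$, and $R(u_*)$ would be infinite since $\min\nu>0$.

\smallskip\noindent{\it Step 3. Strong convergence.} By \eqref{gms}, $\int_\Omega|\nabla|u_\ve|^2|^2=\int_\Omega(1-|u_\ve|^2)\Delta|u_\ve|^2\le C$. Consider a disc $B'\Subset\Omega\setminus\{a_1,\dots,a_D\}$. For almost every radius, and along a subsequence,
\[
\int_{\partial B'}|\partial_\tau u_\ve|^2+\ve^{-2}(1-|u_\ve|^2)^2\le C .
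\]
On $\partial B'$ we may then write $u_\ve=\rho_\ve e^{i\va_\ve}$, with $\rho_\ve\to1$ uniformly and $\va_\ve\to\va_*$ in $H^{1/2}$. Let $\phi\in H^1(B')$ have trace $\va_*$, and let $h_\ve$ be the harmonic extension of $\va_\ve-\va_*$. Extend $\rho_\ve$ by linear interpolation with $1$ across a layer of width $\ve$. Comparison with $\rho_\ve e^{i(\phi+h_\ve)}$ gives $\limsup E_\ve(u_\ve,B')\le E_0(e^{i\phi},B')$. Hence $u_\ve$ is bounded in $H^1(B')$, $u_*$ minimizes $E_0$ in $B'$, and the divergence and curl of $u_\ve$ converge in $L^2(B')$. This gives convergence in $H^1_{loc}$.

\smallskip\noindent{\it Step 4. The representation.} Since $R(u_*)$ is finite near $a_j$, the energy of $u_*$ on dyadic annuli is bounded. By minimality, $|\nabla u_*|\le C/|z-a_j|$. Every blow-up has $R=0$ and is therefore a rotated copy of $U_{-1}$. So the defects are standard.

Solve $w_{\bar z}=ku_*^2w_z$ in $\Omega$, with the coefficient extended by $0$ outside, and compose with a Riemann map. This gives a quasiconformal map $w:\Omega\to\D$. By Theorem \ref{main} and Lemma \ref{ends}, the data of $u_*$ in this coordinate satisfy items 1 and 2. The required $F$ is \eqref{Fu} for $u=u_*$ and $\gamma=-\partial_zu_*$, multiplied by $\diag(e^{\rho/2},e^{-\rho/2})$.
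\end{proof}

\end{document}
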